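\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\mathbf{p}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\rad}{\textnormal{rad}}
\newcommand{\odd}{\textnormal{odd}}
\newcommand{\lo}{\textnormal{lo}}
\newcommand{\hi}{\textnormal{hi}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\ft}{\mathfrak{t}}

\newtheorem{theorem}{Theorem}[section]
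\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title[Stable contracting sphere blow-up for 3d cubic NLS]
{Stable blow-up on a contracting sphere for the 3d cubic NLS in the energy space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that blow-up on a contracting sphere is stable for the radial 3d cubic focusing NLS equation. The initial data whose solutions concentrate in a shell of radius $\sim(T-t)^{1/3}$ and thickness $\sim (T-t)^{2/3}$, with an explicit profile, form a nonempty open subset of $H^1_\rad(\R^3)$. This set is open even for the $H^s$ topology, for every $s$ above the scaling exponent $\frac12$. The solutions form a Dirac mass at the origin and converge in $H^1$ away from it. Particular solutions of this type were constructed by Merle-Rapha\"el-Szeftel \cite{MRS} and Holmer-Perelman-Roudenko \cite{HPR}, and their stability was left open. The proof uses that the 1d cubic soliton is reflectionless: a time-dependent conjugation removes the soliton from the equation for the radiation, and what remains is controlled by Strichartz estimates and a commutator bound.
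\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the 3d cubic focusing nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{E:NLS}
i\partial_t u+\Delta u+2|u|^2u=0\,,\qquad x\in\R^3\,,
\end{equation}
in which the factor $2$ is a normalization. Scaling preserves the $\dot H^{1/2}$ norm. For $s>\frac12$ the equation is locally well-posed in $H^s$, the time of existence is bounded below in terms of the $H^s$ norm, and higher regularity persists; see Cazenave \cite{Caz}. Solutions in the energy space $H^1$ conserve
$$
M(u)=\int|u|^2\,dx\,,\qquad E(u)=\int\big(|\nabla u|^2-|u|^4\big)\,dx\,.
$$

A radial solution concentrated in a thin spherical shell approximately obeys a one-dimensional equation. For the \emph{quintic} nonlinearity that equation is $L^2$ critical, and the shell can blow up at a fixed radius. This was proved, together with stability under radial perturbations, by Rapha\"el \cite{Rap} in 2d and by Rapha\"el-Szeftel \cite{RS} for smoother data in higher dimensions. Holmer-Roudenko \cite{HR} obtained an open set of such data in the energy space $H^1_\rad(\R^3)$, by showing that no regularity is lost away from the singular set. For \eqref{E:NLS}, the analogous mechanism gives axially symmetric solutions that blow up on a circle \cite{HR-circle,Zw}.

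For the cubic nonlinearity the 1d equation is subcritical and its ground state
$$
Q(y)=\sech y\,,\qquad Q''-Q+2Q^3=0\,,
$$
is stable. A shell with this cross-section can still collapse by falling into the origin. The conservation laws then predict the radius $(T-t)^{1/3}$ and the thickness $(T-t)^{2/3}$. This scenario was proposed by Degtyarev-Zakharov-Rudakov \cite{DZR} in 1975, and again by Holmer-Roudenko \cite{HR-cubic} and Fibich-Gavish-Wang \cite{FGW}. The computations in \cite{FGW} indicate that it is stable in the radial class. Merle-Rapha\"el-Szeftel \cite{MRS}, for a range of powers and dimensions, and Holmer-Perelman-Roudenko \cite{HPR}, for \eqref{E:NLS}, proved that such solutions exist. Both proofs build an approximate solution to high order and integrate backward from the blow-up time. This produces special solutions whose entire mass collapses, and gives no information on nearby data. To our knowledge, stability has remained open. Our main result is that it holds.

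To state it, fix a smooth function $\zeta:\R\to[0,1]$ with $\zeta=0$ on $(-\infty,\frac14]$ and $\zeta=1$ on $[\frac12,\infty)$. Given a mass parameter $\mu>0$, a radius $q>0$ and a phase $\gamma\in\R$, put $\lambda=q^2/\mu$ and $y=(|x|-q)/\lambda$, and define the \emph{blow-up core}
\begin{equation}\label{E:core}
U_{\mu,q,\gamma}(x)=\zeta\Big(\frac{|x|}q\Big)\frac{q}{|x|}\,
\frac{e^{i\gamma-iy/\sqrt3}}{\lambda}\,Q(y)
\Big[1+\frac q\mu\Big(\frac{y+y^2\tanh y}{3}-\frac{iy^2}{\sqrt3}\Big)\Big].
\end{equation}
Its mass tends to $8\pi\mu$ as $q\to0$. The correction in brackets has size $\sim1$ in $\dot H^{1/2}$, which is why it is included. We say that a radial $H^1$ solution on $[0,T)$, $T<\infty$, \emph{blows up on a contracting sphere} if there are $\mu>0$, $s>\frac12$ and functions $q(t)>0$, $\gamma(t)$ such that
\begin{equation}\label{E:regime}
\lim_{t\nearrow T}q(t)=0\,,\qquad
\limsup_{t\nearrow T}\|u(t)-U_{\mu,q(t),\gamma(t)}\|_{H^s}<\infty\,.
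\end{equation}
Let $\cP\subset H^1_\rad(\R^3)$ be the set of initial data of all such solutions.

\begin{theorem}\label{T:main}
The set $\cP$ is nonempty and open in $H^1_\rad(\R^3)$. It is also open for the weaker topology induced by the $H^s$ norm, for every $\frac12<s<1$, and $T$ and $\mu$ are continuous on $\cP$ in these topologies. If $u_0\in\cP$, then $q(t)$ and $\gamma(t)$ can be chosen so that the following hold as $t\nearrow T$.
\begin{enumerate}
\item The radius and the blow-up rate are given by
$$
\frac{q(t)^3}{T-t}\to2\sqrt3\,\mu\,,\qquad
q(t)^4\,\|\nabla u(t)\|_{L^2}^2\to\frac{16\pi}3\mu^3\,.
$$
\item The remainder converges above the critical regularity: for some $s>\frac12$,
$$u(t)-U_{\mu,q(t),\gamma(t)}\to u^*\quad\text{in }H^s(\R^3)\,.$$
In particular, $|u(t)|^2\rightharpoonup 8\pi\mu\,\delta_0+|u^*|^2$.
\item No regularity is lost away from the origin: $u(t)\to u^*$ in $H^1(|x|>R)$ for every $R>0$.
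\end{enumerate}
\end{theorem}

Thus an open set of radial data forms a point mass, and blows up at the rate $\|\nabla u\|_{L^2}\sim(T-t)^{-2/3}$, which saturates the universal time-averaged upper bound of \cite{MRS}. In particular, self-similar blow-up is not generic among radial blow-up solutions of \eqref{E:NLS}.

Theorem \ref{T:main} rests on an explicit sufficient condition, in which the perturbation does not have to be small.

\begin{theorem}\label{T:trap}
Let $s>\frac12$, $\mu_0>0$ and $A>0$. There exist $q_*,C>0$ such that if $0<q_0\le q_*$, $\gamma_0\in\R$, and $u_0\in H^1_\rad(\R^3)$ satisfies
$$\|u_0-U_{\mu_0,q_0,\gamma_0}\|_{H^s}\le A\,,$$
then $u_0\in\cP$, with $T\le Cq_0^3$ and $|\mu-\mu_0|\le Cq_0$.
\end{theorem}

Our last result identifies members of $\cP$ from the leading-order profile alone.

\begin{theorem}\label{T:pure}
Let $u$ be a radial $H^1$ solution on $[0,T)$, $T<\infty$. Suppose that there are $\mu>0$ and continuous functions $q(t)\to0$, $\gamma(t)$ such that, with $\lambda$ and $y$ as above, $\rho=u-\lambda^{-1}e^{i\gamma-iy/\sqrt3}Q(y)$ satisfies
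\begin{equation}\label{E:pure}
\|\rho(t)\|_{L^2}\lesssim q(t)\,,\qquad\|\rho(t)\|_{H^1}\lesssim q(t)^{-1}\,.
\end{equation}
Then $u(0)\in\cP$, so $u$ is stable in the sense of Theorem \ref{T:main}.
\end{theorem}

Condition \eqref{E:pure} says that the leading term is accurate up to a relative error $O(q)$. This is the situation in \cite{HPR,MRS}, where the solution follows an expansion in powers of $q$. Our proofs do not use those constructions. We make no claim about nonradial perturbations, about the endpoint $s=\frac12$, or about other powers and dimensions.

Let us describe the proof. The function $v=ru$ is an odd solution of $iv_t+v_{rr}+2r^{-2}|v|^2v=0$ on the line, and we write it as a modulated soliton plus radiation $w$. The radius halves in time $\sim q^3$. During that time the soliton acts on $w$ through a potential of height $q^{-4}$ and width $q^2$. Energy methods, as in \cite{HPR,MRS}, lose a constant factor on each such time interval, and hence a power of $T-t$ overall. Forward in time this loss cannot be afforded, since radiation that is large in $\dot H^{1/2}$ could reach the origin first and blow up there.

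We use instead that the linearization of the 1d cubic NLS at $Q$ is conjugate to the free equation. This is classical. It is contained in Kaup's formulas for the generalized eigenfunctions \cite{Kaup}, a related factorization appears in Chang-Gustafson-Nakanishi-Tsai \cite{CGNT}, and Martel \cite{Mar} used such transformations to prove asymptotic stability. Applied along the accelerating and shrinking soliton, the conjugation leaves two kinds of linear errors. The first is localized in the shell and has height only $q^{-3}$. An odd $H^\sigma$ function is $O(q^{\sigma-1/2})$ at $r=q$, so in the 1d dual Strichartz norm $L^{4/3}_tW^{\sigma,1}_r$ this error gains $q^{3/4-\sigma}$. Hence there is a range of exponents $\sigma>\frac12$ in which both this error and the 3d nonlinearity at the origin are subcritical. The second error comes from the time dependence of the transmission coefficient. It occupies the whole region outside the shell and is not small. However, the transmission coefficient has modulus one, so this term is skew-adjoint up to commutators. For part (3) of Theorem \ref{T:main} we follow the idea of \cite{HR}, and cut the frequencies at a threshold between the blow-up scale $q^{-2}$ and the scale $(T-t)^{-1}\sim q^{-3}$ needed to leave the core.

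We collect standard estimates in \S\ref{S:estimates} and construct the conjugation in \S\ref{S:conj}. The equations for the parameters and the radiation are derived in \S\ref{S:mod}. Theorems \ref{T:trap}, \ref{T:main} and \ref{T:pure} are proved in \S\ref{S:rad}, \S\ref{S:high} and \S\ref{S:pure}, respectively.

\section{Standard estimates}\label{S:estimates}

We identify a radial function $u$ on $\R^3$ with the odd function $v=ru$ on $\R$. This identification commutes with even Fourier multipliers, and $\|u\|^2_{H^s(\R^3)}=2\pi\|v\|^2_{H^s(\R)}$. Equation \eqref{E:NLS} becomes
\begin{equation}\label{E:v}
\partial_tv-i\partial_r^2v=\cC(v)\,,\qquad \cC(v)=2ir^{-2}|v|^2v\,.
\end{equation}
The product rule in $\R^3$ gives, for odd $\varphi$ and $s\ge0$,
\begin{equation}\label{E:cubic}
\|\cC(\varphi)\|_{H^s}\lesssim\|\varphi/r\|_{L^\infty}^2\|\varphi\|_{H^s}\,.
\end{equation}
We write $D=-i\partial$ and $\la f,g\ra=\Re\int f\bar g$. If $F$ is supported in $r>0$, then $F^\odd(r)=F(r)-F(-r)$. Throughout,
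$$
0<\delta\le\tfrac1{12}\,,\qquad\sigma=\tfrac12+\delta\,.
$$
Let $\|F\|_{W^{s,1}}=\|\la D\ra^sF\|_{L^1}$ and $\cN^s(I)=L^1_IH^s+L^{4/3}_IW^{s,1}$.

\begin{lemma}[Strichartz estimates]\label{L:Str}
Let $\varphi$ be an odd solution of $\partial_t\varphi-i\partial_r^2\varphi=F$ on $I=[t_0,t_1]$. Then for $s\geq 0$,
\begin{align*}
\|\varphi-e^{i(t-t_0)\partial_r^2}\varphi(t_0)\|_{L^\infty_IH^s}&\lesssim\|F\|_{\cN^s(I)}\,,\\
\|\la D\ra^s\varphi\|_{L^4_IL^\infty}&\lesssim\|\varphi(t_0)\|_{H^s}+\|F\|_{\cN^s(I)}\,,\\
\|\varphi/r\|_{L^2_IL^\infty}&\lesssim|I|^{\delta/4}\big(\|\varphi(t_0)\|_{H^\sigma}+\|F\|_{\cN^\sigma(I)}\big)\,.
\end{align*}
\end{lemma}

\begin{proof}
The first two are 1d Strichartz estimates \cite{Caz}. For the third, define $a>2$ by $1-\frac2a=\frac\delta2$, and let $(a,p)$ be a 3d admissible pair. Then $\frac3p=\frac12+\frac\delta2<\sigma$. The 3d Strichartz estimate and Sobolev embedding give $\|r^{-1}e^{it\partial_r^2}\varphi_0\|_{L^aL^\infty}\lesssim\|\varphi_0\|_{H^\sigma}$. Combine this with the dual 1d estimate and the Christ-Kiselev lemma \cite{CK}, which applies because $\frac43<a$. Then use H\"older's inequality in time.
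\end{proof}

Given $q>0$ and $0<\lambda\le1$, we write $y=(r-q)/\lambda$ and $\tilde\varphi(y)=\varphi(q+\lambda y)$. For $s>\frac12$, the size of $\varphi$ as seen from the shell is measured by
$$
[\varphi]_s=|\varphi(q)|+\lambda^{s-\frac12}\|\varphi\|_{H^s}
\sim|\tilde\varphi(0)|+\|\tilde\varphi\|_{\dot H^s}+\lambda^s\|\tilde\varphi\|_{L^2}\lesssim\|\tilde\varphi\|_{H^s}\,.
$$

\begin{lemma}[estimates at the scale of the shell]\label{L:scale}
Let $\frac12<s\le1$ and $|\omega(y)|+\la y\ra|\omega'(y)|\lesssim1$. Then
\begin{gather}
\|\la y\ra^{-1}\tilde\varphi\|_{H^s}+\|\omega\tilde\varphi\|_{\dot H^s}\lesssim[\varphi]_s\,,\label{E:Hardy}\\
|\varphi(q)|\lesssim q^{s-\frac12}\|\varphi\|_{H^s}\quad\text{if $\varphi$ is odd.}\label{E:odd}
\end{gather}
Moreover, for $0\le s\le2$,
\begin{equation}\label{E:L1}
\|\varphi\|_{W^{s,1}}\lesssim\lambda^{1-s}\|\la y\ra\tilde\varphi\|_{H^s}\,.
\end{equation}
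\end{lemma}

\begin{proof}
Hardy's inequality for $\tilde\varphi-\tilde\varphi(0)$ gives $\|\la y\ra^{-s}\tilde\varphi\|_{L^2}\lesssim[\varphi]_s$. The bound on $\omega\tilde\varphi$ follows from the Leibniz rule if $s=1$. If $s<1$, it follows from the difference-quotient form of the $\dot H^s$ norm, since
$$\int|\omega(y)-\omega(y')|^2|y-y'|^{-1-2s}\,dy'\lesssim\la y\ra^{-2s}\,.$$
The choice $\omega=\la y\ra^{-1}$ completes \eqref{E:Hardy}. Estimate \eqref{E:odd} is the embedding $H^s\subset C^{s-1/2}$.

For \eqref{E:L1}, expand $\big(\frac{\lambda^2+k^2}{1+k^2}\big)^{s/2}=\big(1-\frac{1-\lambda^2}{1+k^2}\big)^{s/2}$ in a binomial series. This shows that the multiplier is bounded on $L^1$ uniformly in $\lambda$. Hence $\|\varphi\|_{W^{s,1}}\lesssim\lambda^{1-s}\|\la D\ra^s\tilde\varphi\|_{L^1}$, and we apply Cauchy-Schwarz.
\end{proof}

Finally, let $\cS^\ell$ be the class of \emph{localized operators of order $\ell$}. These are the real-linear maps $f\mapsto a(y,D)f+b(y,D)\bar f$ with
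$$
|\partial_y^j\partial_k^l a|+|\partial_y^j\partial_k^l b|\le C_{jlN}\la y\ra^{-N}\la k\ra^{\ell-l}\quad\text{for all }j,l,N\,,
$$
uniformly in any parameters present. We use the following facts from the pseudodifferential calculus \cite[Chap.~VI]{Stein}. Composition on either side with $y$, or with a standard operator of order $\ell'$, maps $\cS^\ell$ into $\cS^\ell$ or $\cS^{\ell+\ell'}$, respectively. If $\omega'$ is a Schwartz function and $b(k)$ is a symbol of order $\ell$, then $[\omega,b(D)]\in\cS^{\ell-1}$. For $S\in\cS^\ell$,
\begin{equation}\label{E:S}
\|\la y\ra Sf\|_{H^{s-\ell}}\lesssim\|\la y\ra^{-1}f\|_{H^s}\,.
\end{equation}

\section{Conjugation to the free flow}\label{S:conj}

Let $\theta=\tanh y$ and $\chi=\frac12(1+\theta)$, and put
$$
L_0=1-\partial_y^2\,,\qquad L_+=L_0-6Q^2\,,\qquad L_-=L_0-2Q^2\,.
$$
The linearized 1d flow is $\partial_\tau g+iLg=0$, where $Lg=L_+\Re g+iL_-\Im g$. Define the real vector space
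$$\cZ=\operatorname{span}\{Q,\ yQ,\ iQ',\ i(yQ)'\}\,.$$
We have $L_-Q=L_+Q'=0$, $L_-(yQ)=-2Q'$ and $L_+(yQ)'=-2Q$, so that $L(i\cZ)\subset\cZ$. Since $\int Q(yQ)'=-\int yQQ'=1$, the pairing between $\cZ$ and $i\cZ$ is nondegenerate.

Define
\begin{align*}
\cD&=(1-\partial_y)^2+4\chi\partial_y+2Q^2\Re\,,&\cK&=(1-\partial_y)^{-2}\cD\,,\\
\cT&=(1+\partial_y)^2-4\chi\partial_y-2Q^2\Re\,,&\cJ&=\cT(1+\partial_y)^{-2}\,,
\end{align*}
and the transmission coefficient $\ft(k)=\big(\frac{1+ik}{1-ik}\big)^2$.

\begin{lemma}[intertwining]\label{L:inter}
We have $\cK\, iL=iL_0\cK$ and $\cK\cJ=1$. If $g\in L^2$ is orthogonal to $\cZ$, then $\cJ\cK g=g$. Modulo $\cS^{-2}$,
\begin{equation}\label{E:K}
\cK\equiv1+\chi\,(\ft(D)-1)\,,\qquad\cJ\equiv1+\chi\,(\ft(D)^{-1}-1)\,.
\end{equation}
\end{lemma}

\begin{proof}
Let $T_-=\partial_y^2-2\theta\partial_y+1$ and $T_+=T_--2Q^2$. Then
$$\cT g=T_+\Re g+iT_-\Im g\,,\qquad \cD g=T_-^*\Re g+iT_+^*\Im g\,.$$
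For $e_\kappa=e^{\kappa y}$ we have $T_-e_\kappa=(1+\kappa^2-2\kappa\theta)e_\kappa$. Using $\theta'=Q^2=1-\theta^2$ and $L_+(Q^2e_\kappa)=(4\kappa\theta-3-\kappa^2)Q^2e_\kappa$, one finds
$$
L_\pm T_\pm e_\kappa=(1-\kappa^2)T_\mp e_\kappa\,,\qquad T_+^*T_-e_\kappa=(1-\kappa^2)^2e_\kappa\,.
$$
Therefore $L_\pm T_\pm=T_\mp L_0$ and $T_+^*T_-=L_0^2$. These identities and their adjoints give $\cD\,iL=iL_0\cD$ and $\cD\cT=L_0^2$, which imply the first two claims.

The kernel of $T_+^*=(\partial_y+\theta)^2$ is spanned by $Q$ and $yQ$. Since $T_-^*\partial_y=\partial_yT_+^*$, the kernel of $T_-^*$ is spanned by their derivatives. Thus $\ker\cK=i\cZ$, and the range of $\cJ$ is orthogonal to $\cZ$. If $g\perp\cZ$, then $g-\cJ\cK g\in i\cZ\cap\cZ^\perp=\{0\}$.

Lastly, \eqref{E:K} follows from $\ft(D)^{\pm1}-1=\pm4\partial_y(1\mp\partial_y)^{-2}$.
\end{proof}

We now move $\cK$ to the shell. Fix $\mu_0>0$ and $B\ge1$, and let $\beta_*=1/\sqrt3$. For parameters $\p=(q,\lambda,\beta,\gamma)$ we write $h=\lambda/q$ and $\mu=q^2/\lambda$. We call $\p$ \emph{admissible} if
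\begin{equation}\label{E:adm}
0<q\le2q_*\,,\qquad\tfrac12\mu_0\le\mu\le2\mu_0\,,\qquad|\beta-\beta_*|\le Bq\,.
\end{equation}
In that case $h\sim q$ and $\lambda\sim q^2$. Through \S\ref{S:rad}, implicit constants depend only on $\delta,\mu_0,B$, and $q_*$ is small in terms of these.

Written without an argument, $\zeta$ means $\zeta(r/q)=\zeta(1+hy)$. Let
$$
(\cG g)(r)=e^{i\gamma-i\beta_*y}g(y)\,,\qquad\cK_h=1+\zeta(\cK-1)\zeta\,,\qquad
\cA\varphi=\big(\cG(\cK_h-1)\cG^{-1}\varphi\big)^\odd\,.
$$
It matters later that $\cG$ contains the constant $\beta_*$ and not $\beta$. The function $\cA\varphi$ vanishes for $|r|\le q/4$, and depends only on the values of $\varphi$ in $r\ge q/4$.

Since $1-\zeta$ is supported in $y\le-1/(2h)$, the function $(1-\zeta)\chi$ is $O(h^N)$ in the Schwartz class for every $N$. Hence \eqref{E:K} gives
\begin{equation}\label{E:Kh}
\cK_h-\cK\in(\zeta^2-1)\chi\,(\ft(D)-1)+h\cS^{-2}\subset h\cS^{-1}\,,\qquad
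[iL_0,\cK_h-\cK]\in h\cS^0\,.
\end{equation}

\begin{lemma}[bounds for the conjugation]\label{L:equiv}
Let $\p$ be admissible and $\frac12<s\le1$. Then
\begin{equation}\label{E:A}
[\cA\varphi]_s\lesssim[\varphi]_s\,,\qquad[\cA\varphi]_2\lesssim[\varphi]_1\,.
\end{equation}
If $w\in H^s$ is odd and satisfies
\begin{equation}\label{E:orth}
\zeta\,\cG^{-1}w\perp\cZ\,,
\end{equation}
then $\phi=w+\cA w$ satisfies $[\phi]_s\sim[w]_s$.
\end{lemma}

\begin{proof}
In the variable $y$, and before the odd extension, $\cA\varphi$ equals $\zeta\chi\, b(D)\tilde\varphi+S\tilde\varphi$. Here $b(k)=\ft(k+\beta_*)-1$ has order $-1$, and $S\in\cS^{-1}$. The second term is bounded in $H^{s+1}$ by $C[\varphi]_s$, by \eqref{E:S} and \eqref{E:Hardy}. For the first, $|b(D)\tilde\varphi(0)|\lesssim[\varphi]_s$ by \eqref{E:Hardy}, and $b(D)$ is bounded on $L^2$ and from $\dot H^s$ to $\dot H^s\cap\dot H^{s+1}$. The function $(\zeta\chi)'$ is bounded in the Schwartz class. So \eqref{E:Hardy} with $\omega=\zeta\chi$ gives the first bound in \eqref{E:A}, and the Leibniz rule gives the second. The same proof applies to the operator $\cA'$ built from $\cJ$ in place of $\cK$.

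It remains to show $[w]_s\lesssim[\phi]_s$. With $g=\cG^{-1}w$ and $f=\cG^{-1}\phi$, we have
$$\zeta f=\cK\zeta g-(1-\zeta^2)(\cK-1)\zeta g\,.$$
Apply $\cJ$ and use \eqref{E:orth}. This gives $\zeta g=\cJ\zeta f+hSg$ with $S\in\cS^{-1}$. Since $(\cK-1)\cJ=-(\cJ-1)$, we obtain $[\cA w+\cA'\phi]_s\lesssim h[w]_s$. As $w=\phi-\cA w$, it follows that $[w]_s\lesssim[\phi]_s+h[w]_s$, and the last term is absorbed.
\end{proof}

\section{Modulation and the equation for the radiation}\label{S:mod}

We add the velocity parameter $\beta$ to the core by setting
$$
V_\p=\big(h^{-1}e^{i\gamma-i\beta y}\,\zeta\,(Q+hP_\beta)\big)^\odd\,,\qquad
P_\beta=\tfrac13(yQ-y^2Q')-i\beta y^2Q\,.
$$
If $\beta=\beta_*$, then $V_\p=rU_{\mu,q,\gamma}$. Let
$$d(\p,\p')=\lambda^{-1}\big(|q-q'|+|\lambda-\lambda'|\big)+|\beta-\beta'|+|\gamma-\gamma'|\,.$$
When $\p$ is admissible and $d(\p,\p')$ is small, differentiation in the parameters gives
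\begin{equation}\label{E:Lip}
\|(V_\p-V_{\p'})(q+\lambda\,\cdot)\|_{H^1}\lesssim q^{-1}d(\p,\p')\,.
\end{equation}

\begin{lemma}[decomposition]\label{L:dec}
Let $\p_0$ be admissible, and let $v\in H^1$ be odd with $\varepsilon=[v-V_{\p_0}]_\sigma\le B$. There exists $\p$, unique in a $d$-ball of fixed radius about $\p_0$, such that $w=v-V_\p$ satisfies \eqref{E:orth}. We have $d(\p_0,\p)\lesssim q_0\varepsilon$ and $[w]_\sigma\lesssim\varepsilon$. If $v$ solves \eqref{E:v}, then $\p$ is $C^1$ in time.
\end{lemma}

\begin{proof}
This is the usual modulation argument \cite{Wei}. Let $Z$ run over the basis of $\cZ$, and regard $h\la\cG^{-1}(v-V_\p),\zeta Z\ra$ as a function of $(q/\lambda_0,\lambda/\lambda_0,\beta,\gamma)$. At $\p_0$ it is $O(q_0\varepsilon)$, by \eqref{E:Hardy}. Its second derivatives are bounded, because derivatives of $\cG^{-1}$ can be moved to the test function. At $h=0$ the parameter derivatives of the core span $i\cZ$, so the differential at $\p_0$ is within $O(q_0)$ of a fixed invertible matrix. The implicit function theorem and \eqref{E:Lip} give the result. The last claim holds since $v\in C^1_tH^{-1}$.
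\end{proof}

We call an $H^1$ solution \emph{decomposed} on a time interval starting at $0$ if $v=V_{\p(t)}+w$ there, with $\p(t)$ admissible and $C^1$, and with $w$ satisfying \eqref{E:orth} and $[w]_\sigma\le B$. For such a solution we always write
$$\phi=w+\cA w\,,\qquad g=\cG^{-1}w\,,\qquad f=\cG^{-1}\phi\,.$$
We use the rescaled time $d\tau=\lambda^{-2}dt$, and define $m=(m_1,\dots,m_4)$ by
\begin{align*}
m_1&=\frac{\lambda_\tau}\lambda+4\beta h\,,&
m_2&=\beta_\tau-\beta\frac{\lambda_\tau}\lambda-\frac43h\,,\\
m_3&=\frac{q_\tau}\lambda+2\beta\,,&
m_4&=\gamma_\tau-1+\beta^2+\beta\frac{q_\tau}\lambda\,.
\end{align*}
The error $\Psi$ of the core is the function supported in $r\ge q/4$ such that
$$i\partial_tV_\p+\partial_r^2V_\p+2r^{-2}|V_\p|^2V_\p=\lambda^{-2}h^{-1}(\cG\Psi)^\odd\,.$$

\begin{lemma}[error of the core]\label{L:Psi}
In the Schwartz class,
$$
\Psi=-im_1(yQ)'+m_2\,yQ-im_3Q'-m_4Q+h^2\Psi_2+O(h^3+h|m|)\,,
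$$
where $\Psi_2=O(1)$ has even real part and odd imaginary part.
\end{lemma}

\begin{proof}
With $W=\zeta(Q+hP_\beta)$, the chain rule gives
\begin{align*}
e^{i(\beta-\beta_*)y}\Psi={}&iW_\tau-L_0W+2(1+hy)^{-2}|W|^2W+i(4\beta h-m_1)(yW)_y\\
&+ih(m_3-2\beta)W+(\tfrac43h+m_2)yW-im_3W_y-m_4W\,,
\end{align*}
and we have
\begin{equation}\label{E:hbeta}
h_\tau=-2\beta h^2+hm_1-h^2m_3\,,\qquad\beta_\tau=4h(\tfrac13-\beta^2)+m_2+\beta m_1\,.
\end{equation}
The cutoff contributes $O(h^N(1+|m|))$, and $\beta-\beta_*=O(h)$. The terms containing $m$ are as stated, so set $m=0$ and expand in $h$. The coefficient of $h^0$ vanishes. That of $h$ is
$$
-LP_\beta+\tfrac43yQ-4yQ^3+i\beta(4yQ'+2Q)\,.
$$
It vanishes as well, because
\begin{gather*}
L_+(yQ)=-4yQ^3-2Q'\,,\qquad L_+(y^2Q')=-2Q'-4yQ+8yQ^3\,,\\
L_-(y^2Q)=-2Q-4yQ'\,.
\end{gather*}
Finally, the map $F(y)\mapsto\overline{F(-y)}$ fixes $Q$ and changes the sign of $P_\beta$ and $\partial_\beta P_\beta$. With $m=0$ and $\zeta$ omitted, it therefore acts on each term above as the substitution $h\mapsto-h$. So it fixes the coefficient $\Psi_2$ of $h^2$.
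\end{proof}

In the moving frame, the free Schr\"odinger operator is
$$
\cH=\lambda^2\cG^{-1}(\partial_t-i\partial_r^2)\cG
=\partial_\tau+iL_0-\frac{\lambda_\tau}\lambda\,y(\partial_y-i\beta_*)-a_1\partial_y+ia_2\,,
$$
where $a_1=q_\tau/\lambda+2\beta_*$ and $a_2=\gamma_\tau-1+\beta_*^2+\beta_*q_\tau/\lambda$. The coefficients $\lambda_\tau/\lambda$, $a_1$, $a_2$ are $O(h+|m|)$. Let $Y=e^{-i(\beta-\beta_*)y}\zeta(Q+hP_\beta)$, and put
$$
\cV g=\frac{4|Y|^2g+2Y^2\bar g}{(1+hy)^2}\,,\qquad\cQ(g)=\frac{4Y|g|^2+2\bar Yg^2}{(1+hy)^2}\,.
$$
Then $\cV-(L_0-L)\in h\cS^0$, and in $r>0$ we have
\begin{equation}\label{E:g}
\cH g=i\cV g+ih\cQ(g)+ih^{-1}\Psi+\lambda^2\cG^{-1}\cC(w)\,.
\end{equation}

\begin{lemma}[motion of the parameters]\label{L:mod}
A decomposed solution satisfies
\begin{equation}\label{E:m}
|m|\lesssim q^2\,,\qquad\frac d{dt}q^3=-2\sqrt3\,\mu+O(q)\,.
\end{equation}
If in addition $[w]_\sigma\lesssim q^\delta$, then
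\begin{equation}\label{E:mubeta}
\Big|\frac{d\mu}{dq}\Big|\lesssim q^\delta\,,\qquad
|\beta-\beta_*|\lesssim\Big(\frac q{q(0)}\Big)^4|\beta(0)-\beta_*|+q^{1+\delta}\,.
\end{equation}
\end{lemma}

\begin{proof}
Differentiate $\la g,\zeta Z\ra=0$ for $Z\in\cZ$, using \eqref{E:g}. Since $L(iZ)\in\cZ$, the term $\la iLg,\zeta Z\ra$ is $O(h[w]_\sigma)$. The last term of \eqref{E:g} is $O(h^2|g|^3)$ on the support of $\zeta$. By \eqref{E:Hardy},
$$|\la\Psi,i\zeta Z\ra|\lesssim h(h+|m|)[w]_\sigma\,.$$
Insert Lemma \ref{L:Psi}. The choices $Z=Q$, $iQ'$, $yQ$, $i(yQ)'$ single out $m_1$, $m_2$, $m_3$, $m_4$ in turn. For the first two, $\Psi_2$ drops out by parity. Hence
$$|m|\lesssim h^2\,,\qquad|m_1|+|m_2|\lesssim h^2([w]_\sigma+h)\,.$$
Since $\frac d{dt}q^3=3\mu(m_3-2\beta)$, this proves \eqref{E:m}.

Next, $(\log q)_\tau=h(m_3-2\beta)$ and $(\log\mu)_\tau=2hm_3-m_1$. If $[w]_\sigma\lesssim q^\delta$, these identities, \eqref{E:hbeta} and \eqref{E:adm} give
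$$
q\frac{d\mu}{dq}=O(q^{1+\delta})\,,\qquad q\frac{d\beta}{dq}=4(\beta-\beta_*)+O(q^{1+\delta})\,.
$$
Integrating the second equation from $q(0)$ down to $q$ gives \eqref{E:mubeta}.
\end{proof}

By \eqref{E:m}, $q$ is decreasing. Let $q_j=2^{-j}q(0)$, and let $I_j$ be the time interval on which $q_{j+1}\le q\le q_j$. Then
\begin{equation}\label{E:Ij}
|I_j|\lesssim q_j^3\,,\qquad|\lambda_t/\lambda|+\lambda^{-2}h\lesssim q_j^{-3}\quad\text{on }I_j\,.
\end{equation}

The next lemma is the central step. The potential $\cV$, which has size one in \eqref{E:g}, is absent from the equation for $\phi$.

\begin{lemma}[equation for the radiation]\label{L:phi}
Let $n(k)=4k/(1+(k+\beta_*)^2)$. A decomposed solution satisfies
\begin{equation}\label{E:phi}
\partial_t\phi-i\partial_r^2\phi
=\Big(i\frac{\lambda_t}\lambda\,\zeta\chi\,n(\lambda D)\phi+\frac h{\lambda^2}\,\cG G\Big)^\odd+(1+\cA)\,\cC(w)\,.
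\end{equation}
Here $G$ is supported in $r\ge q/4$, and for some $S_0,S_1\in\cS^0$,
\begin{equation}\label{E:G}
G=S_0g+S_1f+\cK_h\,i\big(\cQ(g)+h^{-2}\Psi\big)\,.
\end{equation}
The function $h^{-2}\Psi$ is bounded in the Schwartz class.
\end{lemma}

\begin{proof}
Near $r=0$ we have $\phi=w=v$, so it suffices to work in $r>0$, where $f=\cK_hg$. By \eqref{E:g},
$$
\cH f=\big([\cH,\cK_h]+\cK_h\,i\cV\big)g+h\,\cK_h\,i\big(\cQ(g)+h^{-2}\Psi\big)+\lambda^2\cK_h\cG^{-1}\cC(w)\,.
$$
The first two terms are supported in $r\ge q/4$. We compute the operator in the first term modulo $h\cS^0$, using $|m|\lesssim h^2$.

Lemma \ref{L:inter} says that $[iL_0,\cK]+\cK\,i(L_0-L)=0$. By \eqref{E:Kh}, it follows that $[iL_0,\cK_h]+\cK_h\,i\cV\in h\cS^0$. The commutators $[\partial_y,\cK_h]$ and $[i,\cK_h]$ are localized by \eqref{E:K}, and their coefficients $a_1,a_2$ are $O(h)$. The derivative $\partial_\tau\cK_h$ falls only on $\zeta$, so it also lies in $h\cS^0$.

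There remains the dilation term. We have $[y,\ft(D)]=i\ft'(D)$ and $\ft'/\ft=4i/(1+k^2)$. Since $\chi(1-\chi)$ is a Schwartz function, modulo $\cS^0$,
$$
-[y(\partial_y-i\beta_*),\cK_h]\equiv\chi\,(D-\beta_*)\ft'(D)\equiv i\zeta\chi\,n(D-\beta_*)\,\cK_h\,.
$$
The functions $\cK_hg$ and $f$ differ only in $r<0$, and $\zeta\chi\,n(D-\beta_*)(1-\zeta)\in\cS^{-1}$. So we may replace $\cK_hg$ by $f$ at the cost of terms $S_0g+S_1f$. Finally, $\cG\,n(D-\beta_*)\cG^{-1}=n(\lambda D)$. The bound on $\Psi$ follows from Lemma \ref{L:Psi} and \eqref{E:m}.
\end{proof}

We close the section by showing that a bound on $\phi$ is all that \eqref{E:regime} requires.

\begin{lemma}[consequences of bounded radiation]\label{L:concl}
Let $\sigma'=\frac12+\frac\delta2$. If a decomposed solution satisfies $\|\phi\|_{H^\sigma}\lesssim1$, then
\begin{equation}\label{E:w}
[w]_\sigma\lesssim q^\delta\,,\qquad\|w\|_{L^\infty}\lesssim\|w\|_{H^{\sigma'}}\lesssim1\,.
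\end{equation}
If this holds on $[0,T)$ and $q(t)\to0$, then $\mu(t)$ has a limit $\mu_*$, and $u-U_{\mu_*,q,\gamma}$ is bounded in $H^{\sigma'}$ as $t\nearrow T$.
\end{lemma}

\begin{proof}
By \eqref{E:odd} and $\lambda\sim q^2$, we have $[\phi]_\sigma+[\phi]_{\sigma'}\lesssim q^\delta$. By Lemma \ref{L:equiv}, the same holds for $w$. Since $\|w\|_{H^{\sigma'}}\le\lambda^{-\delta/2}[w]_{\sigma'}$, we obtain \eqref{E:w}. Now \eqref{E:mubeta} gives $|\mu-\mu_*|+|\beta-\beta_*|=O(q^{1+\delta})$ as $q\to0$. By \eqref{E:Lip}, $[V_\p-rU_{\mu_*,q,\gamma}]_{\sigma'}=O(q^\delta)$, so this difference is also bounded in $H^{\sigma'}$.
\end{proof}

\section{Control of the radiation}\label{S:rad}

In this section we consider a decomposed solution with
\begin{equation}\label{E:boot}
\|\phi(t)\|_{H^\sigma}\le2B\,.
\end{equation}
We first estimate the terms in \eqref{E:phi}. By \eqref{E:L1} and \eqref{E:Ij}, any source localized in the shell obeys
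\begin{equation}\label{E:source}
\|\lambda^{-2}h\,\cG G\|_{L^{4/3}_{I_j}W^{s,1}}\lesssim q_j^{\frac54-2s}\,\sup_{I_j}\|\la y\ra G\|_{H^s}\,,\qquad0\le s\le2\,.
\end{equation}
The exponent is $-3+2(1-s)+\frac94$.

The symbol $n$ has order $-1$ and vanishes at $0$; the latter is the reason for fixing $\beta_*$ in $\cG$. Hence, for $s\in\{\sigma,1\}$, $0\le s'\le s+1$, and $\omega(y)$ bounded in $C^2$,
\begin{equation}\label{E:n}
\|n(D)\tilde\phi\|_{H^{s+1}}\lesssim\lambda^{s-\frac12}\|\phi\|_{H^s}\,,\qquad
\|\omega\,n(\lambda D)\phi\|_{H^{s'}}\lesssim\lambda^{s-s'}\|\phi\|_{H^s}\,.
\end{equation}

\begin{lemma}[perturbative terms]\label{L:F}
Let $F=\lambda^{-2}h(\cG G)^\odd+(1+\cA)\cC(w)-\cC(\phi)$. For $s\in\{\sigma,1\}$,
$$\|F\|_{\cN^s(I_j)}\lesssim q_j^{\frac54-2s}\big(1+\sup_{I_j}\,[\phi]_s\big)\,.$$
\end{lemma}

\begin{proof}
The product rule gives $\|\la y\ra\cQ(g)\|_{H^s}\lesssim\|g\|_{L^\infty}\|\la y\ra^{-1}g\|_{H^s}$. The operator $\cK_h$ has order zero, so it is bounded on weighted Sobolev spaces. Thus \eqref{E:G}, \eqref{E:S}, \eqref{E:Hardy}, \eqref{E:w} and Lemma \ref{L:equiv} yield $\|\la y\ra G\|_{H^s}\lesssim1+[\phi]_s$. Now apply \eqref{E:source}.

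The terms $\cC(w)-\cC(\phi)$ and $\cA\cC(w)$ involve only the region $|r|\ge q/4$. In them we may replace $r^{-2}$ by $\eta=\zeta(2|r|/q)r^{-2}$, which satisfies $\|\eta\|_{L^\infty}+[\eta]_s\lesssim q^{-2}$. Since $w$ and $\phi$ are bounded, the product rule gives
\begin{equation}\label{E:outer}
[\eta|w|^2w]_s+[\eta|\phi|^2\phi]_s\lesssim q^{-2}(1+[\phi]_s)\,.
\end{equation}
By \eqref{E:A}, both terms have $L^1_{I_j}H^s$ norm $\lesssim q_j^{2-2s}(1+\sup_{I_j}[\phi]_s)$, which is better than required.
\end{proof}

\begin{proposition}[almost conservation]\label{P:almost}
Under \eqref{E:boot}, for all $j$ and all $t,t'\in I_j$,
\begin{equation}\label{E:almost}
\|\phi/r\|^2_{L^2_{I_j}L^\infty}\lesssim q_j^\delta\,,\qquad
\big|\,\|\phi(t)\|_{H^\sigma}^2-\|\phi(t')\|_{H^\sigma}^2\big|\lesssim q_j^\delta\,.
\end{equation}
\end{proposition}

\begin{proof}
We replace the step $\zeta\chi$ in \eqref{E:phi} by a wider one. Let $R=q_j^{-2\delta}$ and $\omega=\zeta(y/R)$. Then $\|\la y\ra(\zeta\chi-\omega)\|_{C^2}\lesssim R$, so by \eqref{E:n},
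$$\|\la y\ra(\zeta\chi-\omega)\,n(D)\tilde\phi\|_{H^\sigma}\lesssim R\lambda^\delta\lesssim1\,.$$
Therefore \eqref{E:source} applies to the difference. Together with Lemma \ref{L:F}, this gives
\begin{equation}\label{E:phi2}
\partial_t\phi-i\partial_r^2\phi=\frac{\lambda_t}\lambda\big(i\omega\,n(\lambda D)\phi\big)^\odd+\cC(\phi)+F'\,,\qquad
\|F'\|_{\cN^\sigma(I_j)}\lesssim q_j^{\frac14-2\delta}\le q_j^\delta\,.
\end{equation}

The first term on the right is $O(1)$ in $L^1_{I_j}H^\sigma$, by \eqref{E:Ij} and \eqref{E:n}. Let $X(t)$ be the $L^2L^\infty$ norm of $\phi/r$ over the part of $I_j$ before time $t$. It is finite by the local theory, because $\phi/r=u$ near the origin. Lemma \ref{L:Str} and \eqref{E:cubic} give $X\lesssim q_j^{3\delta/4}(1+X^2)$, and by continuity $X\lesssim q_j^{3\delta/4}$. This proves the first bound in \eqref{E:almost}. It also gives
\begin{equation}\label{E:S4}
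\|\cC(\phi)\|_{L^1_{I_j}H^\sigma}\lesssim q_j^\delta\,,\qquad\|\la D\ra^\sigma\phi\|_{L^4_{I_j}L^\infty}\lesssim1\,.
\end{equation}

Now pair \eqref{E:phi2} with $\phi$ in $H^\sigma$ and integrate in time. By \eqref{E:boot} and \eqref{E:S4}, the terms $\cC(\phi)$ and $F'$ contribute $O(q_j^\delta)$. In the remaining term the odd extension only produces a factor $2$. Let $\psi=\la D\ra^\sigma\phi$. Since $\omega$ and $n$ are real,
$$
\big\la\la D\ra^\sigma i\omega\,n(\lambda D)\phi,\psi\big\ra
=\big\la i[\la D\ra^\sigma,\omega]\,n(\lambda D)\phi,\psi\big\ra
+\tfrac12\big\la i[\omega,n(\lambda D)]\psi,\psi\big\ra\,.
$$
As a function of $r$, $\omega$ is a smooth step of width $\lambda R$. We have $|\la\xi\ra^\sigma-\la\xi'\ra^\sigma|\le|\xi-\xi'|^\sigma$, and $n$ is Lipschitz. Young's inequality on the Fourier side gives
\begin{align*}
\|[\la D\ra^\sigma,\omega]\|_{L^2\to L^2}&\lesssim\int|\xi|^{\sigma-1}|\widehat{\partial_r\omega}(\xi)|\,d\xi\lesssim(\lambda R)^{-\sigma}\,,\\
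\|[\omega,n(\lambda D)]\|_{L^2\to L^2}&\lesssim\lambda\int|\widehat{\partial_r\omega}(\xi)|\,d\xi\lesssim R^{-1}\,.
\end{align*}
By \eqref{E:n}, $\|n(\lambda D)\phi\|_{L^2}\lesssim\lambda^\sigma$. So the pairing is $O(R^{-\sigma})=O(q_j^\delta)$. Since $\int_{I_j}|\lambda_t/\lambda|\,dt\lesssim1$, the second bound in \eqref{E:almost} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:trap}]
Choose $\delta\le\frac1{12}$ with $\frac12+2\delta\le s$, and let $\p_0=(q_0,q_0^2/\mu_0,\beta_*,\gamma_0)$. By \eqref{E:odd}, $[ru_0-V_{\p_0}]_\sigma\lesssim Aq_0^{2\delta}$. Apply Lemmas \ref{L:dec} and \ref{L:equiv} with $B=1$. We obtain parameters $\p(0)$ for which \eqref{E:orth} holds, with
$$
d(\p_0,\p(0))\lesssim Aq_0^{1+2\delta}\,,\qquad
\|\phi(0)\|_{H^\sigma}\le\lambda(0)^{-\delta}[\phi(0)]_\sigma\le C_0A\,,
$$
where $C_0=C_0(\delta,\mu_0)$. Now fix $B=1+C_0A$, and take $q_*$ small.

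Let $[0,T)$ be the maximal interval on which the solution exists, is decomposed, and satisfies \eqref{E:boot}. By Lemma \ref{L:dec}, $T>0$. By \eqref{E:m}, $T\lesssim q_0^3$ and $q$ decreases. Summing \eqref{E:almost} over $j$, and using \eqref{E:w} and \eqref{E:mubeta}, we find that on $[0,T)$
\begin{gather*}
\|\phi(t)\|^2_{H^\sigma}\le B^2+Cq_0^\delta\,,\qquad[w]_\sigma\lesssim q^\delta\,,\\
|\mu-\mu_0|\lesssim q_0^{1+\delta}\,,\qquad|\beta-\beta_*|\lesssim q^{1+\delta}\,.
\end{gather*}
These estimates strictly improve the bounds in the definition of $T$.

Suppose that $q$ had a positive limit at $T$. Then the parameters would converge and $\|u\|_{H^\sigma}$ would stay bounded. The local theory and Lemma \ref{L:dec} would extend the $H^1$ solution and its decomposition past $T$, contradicting maximality. Hence $q\to0$, and Lemma \ref{L:concl} gives \eqref{E:regime}.
\end{proof}

\section{High frequencies and regularity away from the origin}\label{S:high}

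Let $u$ be a solution as in Theorem \ref{T:trap}, decomposed on $[0,T)$ as in its proof. From now on, constants may depend on $u$.

\begin{lemma}[growth in $H^1$]\label{L:H1}
We have $\|\phi\|_{H^1}\lesssim q^{2\delta-1}$. Consequently $[w]_1\sim[\phi]_1\lesssim q^\delta$ and $\|w\|_{H^1}\lesssim q^{\delta-1}$.
\end{lemma}

\begin{proof}
Let $X_j=\sup_{I_j}\|\phi\|_{H^1}$, so that $[\phi]_1\lesssim q_j^\delta+q_jX_j$ on $I_j$. By \eqref{E:n} with $s=\sigma$ and $s'=1$, the first term on the right of \eqref{E:phi} is $O(q_j^{2\delta-1})$ in $L^1_{I_j}H^1$. For the other terms we use Lemma \ref{L:F}, \eqref{E:cubic} and \eqref{E:almost}. Lemma \ref{L:Str} gives
$$X_j\le X_{j-1}+Cq_j^{2\delta-1}+Cq_j^{-3/4}+Cq_j^\delta X_j\,.$$
Since $\sum q_j^\delta<\infty$ and $2\delta<\frac14$, the claim follows.
\end{proof}

This growth occurs only at frequencies that are too low to leave the core before time $T$. The next lemma makes that precise.

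\begin{lemma}[high-frequency control]\label{L:high}
The right-hand side of \eqref{E:phi} is a sum $F_1+F_2$ of odd functions with
$$\|F_1\|_{\cN^1(I_j)}\lesssim q_j^\delta\,,\qquad\|F_2\|_{\cN^2(I_j)}\lesssim q_j^{\delta-3}\,.$$
\end{lemma}

\begin{proof}
Let $N_j=q_j^{\delta-3}$. On $I_j$, write $\varphi_\lo=P_{\le N_j}\varphi$ and $\varphi_\hi=\varphi-\varphi_\lo$, where $P_{\le N}$ is a smooth Littlewood-Paley projection. Define
$$
\|\varphi\|_{Y_j}=\big\|\min\big(\la D\ra,N_j^{-1}\la D\ra^2\big)\varphi\big\|_{L^2}
\sim\|\varphi_\hi\|_{H^1}+N_j^{-1}\|\varphi_\lo\|_{H^2}\,,
$$
and $K_j=1+\sup_{I_j}\|\phi\|_{Y_j}$. We will construct a splitting with
\begin{equation}\label{E:split}
\|F_1\|_{\cN^1(I_j)}+N_j^{-1}\|F_2\|_{\cN^2(I_j)}\lesssim q_j^\delta K_j\,.
\end{equation}
The norms $Y_j$ decrease with $j$ and are preserved by the free flow. So \eqref{E:split} implies $K_j\le K_{j-1}+Cq_j^\delta K_j$. Hence $K_j\lesssim1$, and the lemma follows.

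By \eqref{E:A} and Lemma \ref{L:H1},
\begin{equation}\label{E:wphi}
\|w-\phi\|_{H^2}\lesssim\lambda^{-3/2}[w]_1\lesssim N_j\,,
\end{equation}
and therefore $\|w\|_{Y_j}\lesssim K_j$.

\emph{Terms of order $-1$.} These go into $F_2$. By \eqref{E:n} with $s=1$ and $s'=2$, the term containing $n(\lambda D)$ is $O(q_j^{2\delta-3})=O(q_j^\delta N_j)$ in $L^1_{I_j}H^2$. By \eqref{E:A} and \eqref{E:outer}, $\cA\cC(w)$ is $O(q_j^{-2})$ in the same norm.

\emph{The cubic term.} We put $\cC(w_\lo)$ into $F_2$ and $\cC(w)-\cC(w_\lo)$ into $F_1$. In $\R^3$, Bernstein's inequality gives
$$\|w_\lo/r\|_{L^\infty}+N_j^{-1}\|\nabla(w_\lo/r)\|_{L^\infty}\lesssim\|w/r\|_{L^\infty}\,.$$
Also $\|w_\hi\|_{L^2}\lesssim N_j^{-1}\|w_\hi\|_{H^1}$. With \eqref{E:cubic} and the Leibniz rule, we get
$$
\|\cC(w)-\cC(w_\lo)\|_{H^1}+N_j^{-1}\|\cC(w_\lo)\|_{H^2}\lesssim\|w/r\|^2_{L^\infty}K_j\,.
$$
Since $w$ is bounded and equals $\phi$ for $|r|\le q/4$, we have $\|w/r\|_{L^\infty}\lesssim\|\phi/r\|_{L^\infty}+q^{-1}$. By \eqref{E:almost}, the integral over $I_j$ of the right-hand side above is $O(q_j^\delta K_j)$.

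\emph{The localized term.} Let $G_2$ be given by \eqref{E:G} with $w,\phi$ replaced by $w_\lo,\phi_\lo$, and let $G_1=G-G_2$. Multiplying both by $\zeta(2r/q)$, we may assume that they are supported in $r>0$. Since $N_j\ge\lambda^{-1}$, for $\varphi\in\{w,\phi\}$ we have
\begin{gather*}
[\varphi_\hi]_1\lesssim\lambda^{1/2}\|\varphi_\hi\|_{H^1}\lesssim\min(1,q_jK_j)\,,\qquad[\varphi_\lo]_1\lesssim1\,,\\
\|\la y\ra^{-1}\tilde\varphi_\lo\|_{H^2}\lesssim[\varphi_\lo]_1+\lambda^{3/2}N_jK_j\lesssim K_j\,.
\end{gather*}
By \eqref{E:S} and the product rule, $\|\la y\ra G_1\|_{H^1}\lesssim q_jK_j$ and $\|\la y\ra G_2\|_{H^2}\lesssim K_j$. According to \eqref{E:source}, the contributions to the left side of \eqref{E:split} are $O(q_j^{1/4}K_j)$ and $O(q_j^{1/4-\delta}K_j)$.
\end{proof}

\begin{proposition}[convergence in the external region]\label{P:ext}
For every $R>0$, $u(t)$ converges in $H^1(|x|>R)$ as $t\nearrow T$.
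\end{proposition}

\begin{proof}
Let $\phi_1$ solve $\partial_t\phi_1-i\partial_r^2\phi_1=F_1$ with $\phi_1(0)=\phi(0)$. Since $\sum_j\|F_1\|_{\cN^1(I_j)}<\infty$, Lemma \ref{L:Str} shows that $\phi_1(t)$ converges in $H^1$. By the bound on $F_2$ and \eqref{E:wphi},
$$\|w-\phi_1\|_{H^2}\lesssim q^{\delta-3}\sim(T-t)^{-1+\delta/3}\,,$$
which is integrable in time.

Let $\psi=\zeta(|r|/R)$ and $z=v-\phi_1$. Then
$$(\partial_t-i\partial_r^2)(\psi z)=-i[\partial_r^2,\psi]z+\psi\,\cC(v)-\psi F_1\,.$$
On the support of $\psi$, the core $V_\p$ tends to zero in $H^2$. So the first term on the right belongs to $L^1_{[0,T)}H^1$. The same is true of the second, because $v$ is bounded on the support of $\psi$ and $\|v\|_{H^1}\lesssim(T-t)^{-2/3}$. The $\cN^1(I_j)$ norms of the third are summable. Hence $\psi z$ converges in $H^1$, and so does $\psi v$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
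By Theorem \ref{T:trap}, $\cP$ is nonempty. Let $u_0\in\cP$ and $\frac12<s\le1$. Decreasing $s$ only strengthens the claim, so we may assume that \eqref{E:regime} holds with this $s$. Let $A-1$ exceed the upper limit in \eqref{E:regime}.

For all $t_1$ close to $T$, Theorem \ref{T:trap}, with this $A$ and with $\mu_0=\mu$, applies to every element of $H^1_\rad$ within $H^s$ distance $1$ of $u(t_1)$. By continuous dependence in $H^s$ and persistence of $H^1$ regularity, all $H^1_\rad$ data close to $u_0$ in $H^s$ evolve into such elements at time $t_1$. Thus $\cP$ is open. Note that $8\pi\mu$ is the mass concentrating at the origin, so $\mu$ is determined by the solution. The bounds in Theorem \ref{T:trap} then give the continuity of $T$ and $\mu$, since $q(t_1)$ is arbitrarily small.

From time $t_1$ on, we use the parameters $q$ and $\gamma$ of the decomposition. The first limit in (1) follows from \eqref{E:m}. The second follows from $\|w\|_{H^1}\lesssim q^{\delta-1}$ and
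$$
4\pi\lambda^2\int_0^\infty|\partial_rV_\p|^2\,dr\to4\pi\mu\int\big(Q'^2+\beta_*^2Q^2\big)\,dy=\frac{16\pi}3\mu\,.
$$
Proposition \ref{P:ext} defines $u^*$ and proves (3). By Lemma \ref{L:concl}, the remainder $u-U_{\mu,q,\gamma}$ is bounded in $H^{\sigma'}(\R^3)\subset L^3$, so its mass in small balls is uniformly small. Together with (3), this shows that it converges to $u^*$ in $L^2$. Interpolation gives (2) for every $s<\sigma'$.
\end{proof}

\section{Application to solutions whose entire mass collapses}\label{S:pure}

The bounds \eqref{E:pure} control the remainder only in $H^{1/2}$. To prove Theorem \ref{T:pure}, we use \eqref{E:phi} to gain a power of $q$ in $L^2$.

\begin{proof}[Proof of Theorem \ref{T:pure}]
Take $\delta=\frac1{34}$, so that $\sigma=\frac9{17}$. By \eqref{E:core}, the function $u-U_{\mu,q,\gamma}$ also satisfies \eqref{E:pure}. By Lemma \ref{L:dec} and \eqref{E:Lip}, for some $B$ the solution is decomposed on an interval ending at $T$, with $q\to0$ and $\|\tilde w\|_{H^1}\lesssim1$. We move the time origin to the start of this interval. Since $\cK_h$ has order zero, $\|\tilde\phi\|_{H^1}\lesssim1$ as well. Thus, for $\varphi\in\{w,\phi\}$,
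$$\|\varphi\|_{L^2}\lesssim q\,,\qquad\|\varphi\|_{L^\infty}\lesssim1\,,\qquad\|\varphi\|_{H^1}\lesssim q^{-1}\,.$$
Lemma \ref{L:phi} applies. We have $\|\la y\ra G\|_{L^2}\lesssim1$ and $\|(1+\cA)\cC(w)-\cC(\phi)\|_{L^2}\lesssim q^{-1}$.

Let $\psi_j=\zeta(2|r|/q_j)$. On $I_j$, the commutator $[\partial_r^2,\psi_j]\phi$ is $O(q_j^{-2})$ in $L^2$, and so is the product of $\psi_j$ with the right-hand side of \eqref{E:phi}. Lemma \ref{L:Str} gives
$$\|\psi_j\phi\|_{L^4_{I_j}L^\infty}\lesssim q_j\,.$$

Next pair \eqref{E:phi} with $\phi$ in $L^2$. We have $\la\cC(\phi),\phi\ra=0$, and the term containing $n(\lambda D)$ reduces to the localized commutator $[\zeta\chi,n(D)]$. Therefore
$$
\Big|\frac d{dt}\|\phi\|_{L^2}^2\Big|\lesssim q^{-1}\|\la y\ra^{-1}\tilde\phi\|_{L^2}+1\lesssim q^{-1}\|\psi_j\phi\|_{L^\infty}+1\,.
$$
In the last step we used that $|y|\gtrsim q^{-1}$ wherever $\psi_j\neq1$. The integral over $I_j$ is $O(q_j^{9/4})$. Since $\|\phi(t)\|_{L^2}\to0$, summing over the later intervals gives $\|\phi\|_{L^2}\lesssim q^{9/8}$. By interpolation,
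$$\|\phi\|_{H^\sigma}\lesssim q^{\frac98(1-\sigma)-\sigma}=1\,,$$
and Lemma \ref{L:concl} gives \eqref{E:regime}.
\end{proof}

\end{document}
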